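\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title{Roughening transition of integer-valued height functions on uniform random planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
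\maketitle

\begin{abstract}
We consider integer-valued height functions on the uniform infinite planar triangulation, quadrangulation and map. We prove that the integer-valued Gaussian free field is almost surely delocalised at high temperature and localised at low temperature. The same holds for the solid-on-solid model and for the height function dual to the XY model. The main difficulty is that the degrees are unbounded: there are recurrent limits of finite planar graphs, with exponential degree tails, on which the field is localised at all temperatures. We overcome it by obtaining a uniform map from a map of bounded degree through random identifications of vertices, which remain sparse even after conditioning on the bounded-degree map.
\end{abstract}

\section{Introduction}
The purpose of this work is to show that the integer-valued Gaussian free field has a rough phase on uniform infinite random planar maps.

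A height function on a graph assigns an integer $h_x$ to each vertex $x$. In the integer-valued Gaussian free field at inverse temperature $\lambda$, it has weight $\exp(-\frac\lambda2\sum_{xy}(h_x-h_y)^2)$, where the sum runs over the edges. One sets the heights to zero outside a large finite set and asks whether the height at a fixed vertex remains tight. The field is called localised if it does, and delocalised, or rough, if it does not.

On $\Z^2$, a Peierls argument gives localisation for large $\lambda$, and Fr\"ohlich and Spencer~\cite{FS} proved delocalisation for small $\lambda$. Lammers~\cite{La} found a percolation proof of delocalisation for periodic planar graphs of degree at most three. It was extended to other periodic planar graphs and applied to several models in~\cite{AHPS,EL,LO}. Quenched disorder was treated by Dario and Garban~\cite{DG}, for the XY model on percolation clusters and Poisson--Voronoi graphs, and by Dario, van Engelenburg and Garban~\cite{DEG}, for height functions. Their environments can be coarse-grained to $\Z^2$.

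Uniform random planar maps have no such underlying lattice. The real-valued Gaussian free field is delocalised exactly on recurrent graphs, so for that field the question is answered by the recurrence theorem of Gurel-Gurevich and Nachmias~\cite{GGN}. Their theorem, which builds on~\cite{BS}, applies to every distributional limit of finite planar graphs whose root degree has an exponential tail. For the integer-valued field these hypotheses are not sufficient (Remark~\ref{rem:canopy}), and to our knowledge the existence of a rough phase on uniform maps was open. Dario and Garban~\cite[Section 1.3]{DG} point out that vertices of large degree obstruct the method of~\cite{FS}, and that lack of translation invariance obstructs the method of~\cite{La}. Both obstacles are present here.

We will split each vertex of large degree into a binary tree of vertices of bounded degree. The original field is recovered, up to a bounded change of temperature, by forcing the heights to be constant on these trees. Binary trees also replace vertices in~\cite{GGN}. The new point is that we choose the trees at random, in such a way that they cannot be recognised in the resulting map. Conditionally on that map, the trees are subcritical. This lets us average the constraints into a small modification of the weight, by a comparison between quenched and annealed disorder of the kind used in~\cite{DG,DEG}. The modified model lives on a planar graph of degree at most three, where a non-periodic version of Lammers' argument applies.

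Section~\ref{sec:def} contains the definitions and Section~\ref{sec:results} the statements. The random splitting is constructed in Section~\ref{sec:cut}, on the dual map, where it amounts to cutting faces along chords. Section~\ref{sec:aux} collects auxiliary results, and the main proofs are in Section~\ref{sec:proofs}.

\subsection{Overview of the main results}
Let each edge $xy$ contribute a factor $f(h_x-h_y)$, where $f$ is a mixture of Gaussians with $f(0)=1$. On each of the three infinite maps, almost surely:
\begin{itemize}
\item If $f(1)$ is close enough to $1$, the heights are delocalised (Theorem~\ref{thm:deloc}).
\item If $\sum_{k\ne0}f(k)<1/3$, the heights are localised (Proposition~\ref{prop:loc}).
\item The integer-valued Gaussian free field has a non-trivial critical point (Corollary~\ref{cor:crit}).
\end{itemize}
These are quenched results: the map is not reweighted by a partition function. We do not determine how fast the variance grows in the rough phase.

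\section{Definitions}\label{sec:def}
Graphs are connected and locally finite, and may have loops and multiple edges. We write $B_r(x)$ for the set of vertices at distance at most $r$ from $x$. If all degrees are at most three, then $|B_r(x)|\le3\cdot2^r$.

\subsection{Uniform infinite planar maps}
Our maps are planar and rooted at a half-edge, so they have no non-trivial automorphisms. Every edge has two \emph{sides}, and the degree of a face is the number of sides incident to it. We treat three cases in parallel:
\[
\textbf{(T)}\ \text{triangulations},\qquad
\textbf{(Q)}\ \text{quadrangulations},\qquad
\textbf{(M)}\ \text{all maps}.
\]
Let $G_n$ be uniform among the maps of the given kind with $n\ge1$ edges, and let $\rho$ be its root vertex. Here $n$ is a multiple of $3$ in case (T) and of $2$ in case (Q). Let $\cC_n$ be the set of duals of these maps. It consists of the $3$-regular, the $4$-regular, or all maps with $n$ edges. We use three known facts.
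\begin{enumerate}
\item[(F1)] There is an infinite random map $G_\infty$ such that, for every $r$, the ball of radius $r$ around the root of $G_n$ converges in law to that of $G_\infty$. See~\cite{AS,St} for (T), \cite{Kr} for (Q), and~\cite{MN} for (M).
\item[(F2)] One has $|\cC_n|\sim c_1c_2^nn^{-5/2}$ along the allowed values of $n$, for positive constants $c_1,c_2$~\cite{MNS,Tu}. Hence, for some $C_0$ and all allowed $n$, we have $|\cC_{n+3}|\le C_0|\cC_n|$ in cases (T) and (M), and $|\cC_{n+2}|\le C_0|\cC_n|$ in case (Q).
\item[(F3)] The bond percolation threshold of $G_\infty$ is almost surely $(2\sqrt3-1)/11$, $1/3$ and $1/2$ in the three cases~\cite{BCM,MN}.
\end{enumerate}

\subsection{Height functions}
Let $G=(V,E)$ be a graph and $\Lambda\subsetneq V$ a finite set. Orient the edges arbitrarily and write $\nabla_eh$ for the increment of $h$ along $e$. For an even summable function $f:\Z\to(0,\infty)$, let $\mu^f_\Lambda$ be the probability measure on functions $h:V\to\Z$ vanishing outside $\Lambda$ given by
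\[
\mu^f_\Lambda(h)\ \propto\prod_{e\text{ meeting }\Lambda}f(\nabla_eh).
\]

\begin{defn}
The model is \emph{delocalised} if $\sup_k\mu^f_{\Lambda_j}(h_x=k)\to0$ for every vertex $x$ and every sequence of finite sets $\Lambda_j\uparrow V$. It is \emph{localised} if $\inf_\Lambda\mu^f_\Lambda(h_x=0)>0$ for every $x$.
\end{defn}

\begin{defn}
A \emph{Gaussian mixture} is a summable function on $\Z$ of the form $f(k)=\int e^{-\lambda k^2/2}\kappa(d\lambda)$, where $\kappa$ is a probability measure on $(0,\infty)$.
\end{defn}

Examples are $e^{-\beta|k|^\alpha}$ for $0<\alpha\le2$, which is the solid-on-solid model when $\alpha=1$, and the Bessel weight $I_k(\beta)/I_0(\beta)$ dual to the XY model; see~\cite{HW,AHPS}.

For $\omega\subset E$, let $\cL(\Lambda,\omega)$ be the group of functions $h:V\to\Z$ which vanish outside $\Lambda$ and satisfy $\nabla_eh=0$ for all $e\in\omega$. We call the edges of $\omega$ \emph{rigid}. We write $\gamma^\lambda_{\Lambda,\omega}$ for the probability measure on $\cL(\Lambda,\omega)$ proportional to $\exp(-\frac\lambda2\sum_e(\nabla_eh)^2)$.

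\subsection{Cutting faces}\label{sec:defcut}
Let $\mathsf t_m$ be the plane tree with vertices $1,\dots,m+1$ in which the parent of $i\ge2$ is $\lfloor i/2\rfloor$. Its contour, started from the vertex $1$, has $2m$ steps and traverses each edge twice.

Let $F$ be a face of a map in $\cC_n$. Let $x_1,\dots,x_{2m}$ be midpoints of sides of $F$, listed in contour order and lying on distinct edges. To \emph{cut $F$ along $\mathsf t_m$}, we place a new vertex at each $x_j$. We then draw a chord in $F$ from $x_j$ to $x_{j'}$ whenever steps $j$ and $j'$ of the contour traverse the same edge of $\mathsf t_m$. The chords do not cross. In case (Q), we also contract every chord to a vertex. The root half-edge is kept.

The new map belongs to $\cC_{n+3m}$ in cases (T) and (M), and to $\cC_{n+2m}$ in case (Q). The face $F$ is replaced by \emph{pieces} $P_1,\dots,P_{m+1}$, indexed by the vertices of $\mathsf t_m$. Several faces may be cut at once, provided that no edge is subdivided twice. The number of edges then grows by a factor of at most $5/2$. A face which is not cut is regarded as its own piece $P_1$.

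In cases (T) and (M), a \emph{gate} of a face is one of its sides, and it leads to the face on the other side of that edge. In case (Q), a gate of a face is one of its corners, and it leads to the face containing the opposite corner. Every gate has a reverse gate, and a face of degree $d$ has $d$ gates.

\begin{defn}
A \emph{polymer} $\tau$ of size $|\tau|=m\ge1$ in a map consists of faces $P_1,\dots,P_{m+1}$ and gates $g_2,\dots,g_{m+1}$, where $g_i$ leads from $P_{\lfloor i/2\rfloor}$ to $P_i$.
\end{defn}

Cutting a face produces a polymer in the new map, with one gate for each chord.

\section{Main results}\label{sec:results}
All statements about $G_\infty$ hold in each of the cases (T), (Q) and (M).

\subsection{Height functions on uniform infinite maps}
\begin{thm}\label{thm:deloc}
There is a constant $\eta_0>0$ such that, almost surely, the height function on $G_\infty$ is delocalised for every Gaussian mixture $f$ with $f(1)\ge1-\eta_0$.
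\end{thm}

This covers $e^{-\beta|k|^\alpha}$ for small $\beta$ and $I_k(\beta)/I_0(\beta)$ for large $\beta$. The other phase follows from a routine comparison with percolation.

\begin{prop}\label{prop:loc}
Almost surely, the height function on $G_\infty$ is localised for every Gaussian mixture $f$ with $\sum_{k\ne0}f(k)<1/3$.
\end{prop}

\begin{corollary}\label{cor:crit}
Almost surely, there is $\lambda_c=\lambda_c(G_\infty)\in[2\eta_0,4]$ such that the integer-valued Gaussian free field on $G_\infty$ is delocalised for $\lambda<\lambda_c$ and localised for $\lambda>\lambda_c$. In the second case, the variance at each vertex is bounded uniformly in $\Lambda$.
\end{corollary}

\begin{remark}\label{rem:canopy}
Theorem~\ref{thm:deloc} does not follow from planarity, recurrence and degree tails. Take the canopy tree, the limit of complete binary trees seen from a uniform vertex. Replace each edge between heights $k-1$ and $k$ above the leaves by $k$ parallel edges. The root has height $k$ with probability $2^{-k-1}$, so its degree has an exponential tail. The graph is recurrent because $\sum1/k=\infty$. Now let $\Lambda$ be the subtree below some vertex. The increments of the integer-valued Gaussian free field along the tree are then independent. The variance at a leaf is therefore at most $\sum_{k\ge1}\sum_{j\in\Z}j^2e^{-\lambda kj^2/2}$, which is finite for every $\lambda>0$.
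\end{remark}

\subsection{Coupling with maps of bounded degree}
For $z\in[1/2,1)$, let $M$ be a random map with $\P(M=\m)$ proportional to $z^n/|\cC_n|$ for $\m\in\cC_n$.

\begin{thm}\label{thm:coupling}
There is an integer $D$, independent of $z$, with the following property. One can cut some faces of $M$ at random so that the resulting map $\hat M$ and the resulting set of polymers $\cT$ satisfy:
\begin{enumerate}
\item[(a)] All faces of $\hat M$ have degree at most $D$.
\item[(b)] For every map $\hat\m$, every set $\cA$ of polymers of $\hat\m$ and every $\tau\in\cA$,
\[
\P(\hat M=\hat\m,\ \cT=\cA)\le(8D)^{-|\tau|}\,\P(\hat M=\hat\m,\ \cT=\cA\setminus\{\tau\}).
\]
\end{enumerate}
\end{thm}

By (a), at most $D^m$ polymers of size $m$ start at a given face. So (b) says that $\cT$ is subcritical, whatever the value of $\hat M$.

The second ingredient of Theorem~\ref{thm:deloc} concerns the weight
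\begin{equation}\label{eq:phi}
\varphi(k)=e^{-k^2/4}\big(1+\tfrac12\ind_{\{k=0\}}\big).
\end{equation}
It is log-concave because $3/2\le e^{1/2}$, and it satisfies $1/2<\varphi(1)/\varphi(0)<1$. We write $\nu_\Lambda=\mu^\varphi_\Lambda$.

\begin{prop}\label{prop:cubic}
For every $\eps>0$ there is $r$ such that every finite planar graph $H=(V,E)$ with degrees at most three and $|V|>3\cdot2^r$ satisfies
\[
\sum_{x\in V}\nu_{B_r(x)}(h_x=0)\le\eps|V|.
\]
\end{prop}

\section{Random cutting of large faces}\label{sec:cut}
Let $K$ be a large multiple of $20$, to be fixed in Section~\ref{sec:pfcoupling}, and put $D=10K$.

\subsection{Markings}
Cutting a face increases the degrees of neighbouring faces. We therefore measure faces by a length which is not affected when a neighbour is cut.

A \emph{marking} of a map gives each edge one of three states: it is either \emph{short}, or \emph{long} with exactly one of its two sides marked. Short edges have length $1$ and long edges have length $2$. The contour of a face $F$ becomes an oriented circle of some length $\ell(F)$. Its \emph{integer points} are the points at integer distance from the corners, and its \emph{ports} are the midpoints of its marked sides. A \emph{window} is a half-open arc $[a,a+K)$ starting at an integer point $a$.

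A face is \emph{large} if $\ell(F)>D$. A marking is \emph{admissible} if every window of every large face contains at least $K/20$ ports. Let $a(\m)$ be the proportion of the markings of $\m$ which are admissible.

\begin{lemma}\label{lem:LLL}
For $K$ large enough, $a(\m)>0$ for every map $\m$. Moreover, if $\m_1$ is obtained from $\m$ by cutting along $\mathsf t_m$ a face $F$ of degree at most $4Km$, then $a(\m_1)\le2^ma(\m)$.
\end{lemma}

\begin{proof}
Give the edges independent uniform states. For a side $\sigma$ of a face $F'$, let $\cE_\sigma$ be the event that $F'$ is large and that a window starting at the initial point or at the midpoint of $\sigma$ contains fewer than $K/20$ ports. The marking is admissible exactly when none of these events occurs.

We associate with $\sigma$ a set of edges, its \emph{support}, whose states determine $\cE_\sigma$. If $\deg F'\le D$, the support consists of all edges of $F'$. If $\deg F'>D$, then $F'$ is large for every marking, and the support consists of the edges of $\sigma$ and of the next $K$ sides. Each support has at most $D$ edges, and each edge lies in the supports of at most $2D$ sides.

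If $\deg F'\le5K$, then $\cE_\sigma$ is empty. Otherwise the $K/2-1$ sides following $\sigma$ are distinct, and their midpoints lie in each of the windows considered. These sides belong to at least $K/4-1$ distinct edges. Independently, each of these edges provides a port with probability at least $1/3$. Since $1/12>1/20$, Hoeffding's inequality gives $\P(\cE_\sigma)\le e^{-cK}$ for large $K$, with $c>0$ an absolute constant.

Put $\xi=2e^{-cK}$ and take $K$ so large that $(1-\xi)^{2D^2}\ge1/2$. The Lov\'asz local lemma, in the conditional form established in the proof of~\cite[Lemma 5.1.1]{AlSp}, gives
\begin{equation}\label{eq:LLL}
\P\Big(\cE_\sigma\,\Big|\,\bigcap_{\sigma'\in S}\cE_{\sigma'}^c\Big)\le\xi
\end{equation}
for every set $S$ of sides. In particular $a(\m)>0$.

Now let $S_0$ be the set of sides of $\m$ which do not belong to $F$ and whose support contains none of the $2m$ subdivided edges. There are at most $4Km+4Dm\le5Dm$ other sides. For $\sigma\in S_0$, the event $\cE_\sigma$ is the same function of the same edges in $\m_1$ as in $\m$. By~\eqref{eq:LLL},
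\[
a(\m_1)\le\P\Big(\bigcap_{\sigma\in S_0}\cE_\sigma^c\Big)\le(1-\xi)^{-5Dm}a(\m)\le2^ma(\m).\qedhere
\]
\end{proof}

\subsection{The cutting procedure}\label{sec:procedure}
Given $M$, choose a uniform admissible marking. Then do the following independently for each large face $F$. Put $m=\lfloor\ell(F)/(2K)\rfloor$ and choose a uniform integer point of the contour as origin. For $1\le j\le2m$, choose independently a uniform port $x_j$ in the window $[(j-1)K,jK)$.

Let $\pi_F$ be the law of $\mathbf x_F=(x_1,\dots,x_{2m})$. It depends only on the contour circle and its ports. By admissibility,
\begin{equation}\label{eq:entropy}
\pi_F(\mathbf x)\le(20/K)^{2m}\quad\text{for every }\mathbf x.
\end{equation}

Cut every large face $F$ along $\mathsf t_m$ at the points $\mathbf x_F$. An edge carries at most one port, so no edge is subdivided twice. Call the resulting map $\hat M$, and let $\cT$ be the set of polymers produced. We mark $\hat M$ by declaring the chords and the halves of the subdivided edges to be short. All other edges keep their states.

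Two properties of this construction will be needed.
\begin{enumerate}
\item[(P1)] Cutting $F$ changes neither the contour circle nor the ports of any other face. Indeed, only unmarked sides of other faces are affected, and such a side, of length $2$, is replaced by two unmarked sides of length $1$.
\item[(P2)] No piece of $F$ is large. Indeed, the arc from $x_j$ to $x_{j+1}$ is shorter than $2K$, and the arc from $x_{2m}$ to $x_1$ is shorter than $4K$. A piece is bounded by at most three arcs and three chords, so its length is at most $8K+3\le D$.
\end{enumerate}

\section{Auxiliary results}\label{sec:aux}
\subsection{Gaussian measures on lattices}
The inequalities in this subsection are due to Regev and Stephens-Davidowitz~\cite{RSD} or follow directly from theirs. They were applied to height functions in~\cite{AHPS}. We include the short proofs.

\begin{lemma}\label{lem:RSD}
Let $\cL$ be a discrete subgroup of $\R^d$. For $v\in\R^d$, let $\Sigma_v$ be the covariance matrix of the probability measure on $v+\cL$ proportional to $e^{-|y|^2/2}$. Then $\Sigma_v\ge\Sigma_0$ and $\Sigma_0\le I$ as quadratic forms.
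\end{lemma}

\begin{proof}
Put $\Theta(v)=\sum_{y\in\cL}e^{-|y+v|^2/2}$, and $\theta_c(v)=\sum_{y\in c}e^{-|y+v|^2/4}$ for $c\in\cL/2\cL$. The change of variables $(y,y')\mapsto(y+y',y-y')$ gives
\[
\Theta(v)\Theta(w)=\sum_c\theta_c(v+w)\theta_c(v-w).
\]
The Cauchy--Schwarz inequality and the case $w=0$ of this identity yield
\[
\Theta(v)^2\Theta(w)^2\le\Theta(0)^2\Theta(v+w)\Theta(v-w).
\]
Take logarithms and expand to second order at $w=0$. The Hessian of $\log\Theta$ at $v$ is $\Sigma_v-I$, so we obtain $\Sigma_v\ge\Sigma_0$. By Poisson summation, $\Theta$ is maximal at $0$, which gives $\Sigma_0\le I$.
\end{proof}

For a free abelian group $\cL$ of finite rank with a positive definite quadratic form $Q$, let $\P_{\cL,Q}$ be the probability measure on $\cL$ proportional to $e^{-Q/2}$. Conditioning on the coset of a subgroup $\cN$ and applying Lemma~\ref{lem:RSD}, we get
\begin{equation}\label{eq:sub}
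\E_{\cN,Q}[Q_1]\le\E_{\cL,Q}[Q_1]\quad\text{for every quadratic form }Q_1\ge0.
\end{equation}

\begin{lemma}\label{lem:compare}
Let $T:\cL'\to\cL$ be a homomorphism. Let $Q$ and $Q'$ be positive definite forms on $\cL$ and $\cL'$ with $Q\circ T\le Q'$. Then, for every subgroup $\cN\subset\cL$,
\[
\P_{\cL,Q}(\cN)\le\P_{\cL',Q'}(T^{-1}\cN).
\]
\end{lemma}

\begin{proof}
The probability of a subgroup is non-decreasing in the form. Indeed, if $Q_t=Q+tQ_1$ with $Q_1\ge0$, then by~\eqref{eq:sub},
\[
\frac d{dt}\log\P_{\cL,Q_t}(\cN)=\tfrac12\big(\E_{\cL,Q_t}[Q_1]-\E_{\cN,Q_t}[Q_1]\big)\ge0.
\]
Apply this to the subgroup $\cN\times\cL'$ of $\cL\times\cL'$, with the forms $Q(g)+\eps Q'(h)+tQ(g-Th)$. Comparing $t=0$ with $t\to\infty$ gives
\[
\P_{\cL,Q}(\cN)\le\P_{\cL',\,Q\circ T+\eps Q'}(T^{-1}\cN)\le\P_{\cL',(1+\eps)Q'}(T^{-1}\cN).
\]
Now let $\eps\to0$.
\end{proof}

In particular, $\gamma^\lambda_{\Lambda,\omega}(h_x=0)$ and $\gamma^\lambda_{\Lambda,\omega}(\nabla_eh=0)$ are non-decreasing in $\lambda$ and in $\omega$, and non-increasing in $\Lambda$.

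\subsection{One-point marginals}
\begin{lemma}\label{lem:posdef}
Let $\Phi\ge0$ be a positive definite function on $\Z^\Lambda$ and let $u:\Z^\Lambda\to\Z$ be a homomorphism. Then $Z(k)=\sum_{h:\,u(h)=k}\Phi(h)$ satisfies $Z(k)\le Z(0)$ for all $k$.
\end{lemma}

\begin{proof}
Multiplying by $e^{-\eps|h|^2}$ and using monotone convergence, we may assume that $\Phi$ is summable. The numbers $Z(k)$ are then the Fourier coefficients of the non-negative function $t\mapsto\sum_h\Phi(h)e^{itu(h)}$.
\end{proof}

For a Gaussian mixture $f$, this gives
\begin{equation}\label{eq:posdef}
\mu^f_\Lambda(h_x=k)\le\mu^f_\Lambda(h_x=0),\qquad\mu^f_\Lambda(\nabla_eh=k)\le f(k).
\end{equation}
For the second bound, take for $\Phi$ the product of the weights of the edges other than $e$. Thus $h_x-h_y$ is tight, uniformly in $\Lambda$. It follows that the model is delocalised as soon as, for one vertex $x$, we have $\mu^f_{\Lambda_j}(h_x=0)\to0$ for all $\Lambda_j\uparrow V$.

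The log-concavity in the next lemma is due to Sheffield~\cite[Section 8.2]{Sh}.

\begin{lemma}\label{lem:logconc}
If $f$ is log-concave, then $\mu^f_\Lambda$ is positively associated, and the variance of $h_x$ is at most $200/\mu^f_\Lambda(h_x=0)^2$.
\end{lemma}

\begin{proof}
Merge the vertices outside $\Lambda$ into one vertex $\partial$. The product of the edge weights is log-supermodular on $\Z^{\Lambda\cup\{\partial\}}$ and invariant under adding constants. Positive association follows from the FKG inequality.

Let $x\in\Lambda$ and $\pi(k)=\mu^f_\Lambda(h_x=k)$. Apply the four functions theorem~\cite{AD} to the sets $\{h_\partial=0,\,h_x=k+1\}$ and $\{h_\partial=1,\,h_x=k\}$. This gives $\pi(k+1)\pi(k-1)\le\pi(k)^2$. So $\pi$ is even and log-concave. With $k_0=\lceil1/\pi(0)\rceil$, we have $\pi(k_0)\le1/(2k_0+1)\le\pi(0)/2$, and hence $\pi(jk_0)\le2^{-j}\pi(0)$ for $j\ge0$. The variance is at most $2k_0^3\pi(0)\sum_{j\ge0}(j+1)^22^{-j}=24k_0^3\pi(0)$, and $k_0\le2/\pi(0)$.
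\end{proof}

\subsection{Annealed rigid edges}
Let $H=(V,E)$ be a finite graph. Expanding the product of the weights~\eqref{eq:phi} extends $\nu_\Lambda$ to a measure on pairs $(h,\omega)$, with $\omega\subset E$, which is proportional to
\[
2^{-|\omega|}\,\ind_{\{h\in\cL(\Lambda,\omega)\}}\exp\Big(-\frac14\sum_e(\nabla_eh)^2\Big).
\]
Given $\omega$, the law of $h$ is $\gamma^{1/2}_{\Lambda,\omega}$. Put $v_\Lambda(x)=\nu_\Lambda[h_x^2]$.

\begin{lemma}\label{lem:annealed}
\begin{enumerate}
\item[(a)] Under $\nu_\Lambda$, the set $\omega$ dominates Bernoulli percolation of parameter $1/10$, and $\nu_\Lambda[(\nabla_eh)^2]\le2$ for every edge $e$.
\item[(b)] If $x\in\Lambda\subset\Lambda'\subsetneq V$, then
\[
\nu_{\Lambda'}\Big[\nu_{\Lambda'}\big[h_x\,\big|\,h_y,\ y\notin\Lambda\big]^2\Big]\le v_{\Lambda'}(x)-v_\Lambda(x).
\]
In particular, $v_\Lambda(x)$ is non-decreasing in $\Lambda$.
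\end{enumerate}
\end{lemma}

\begin{proof}
Given $\omega\setminus\{e\}$, the odds that $e\in\omega$ equal
\begin{equation}\label{eq:odds}
\tfrac12\gamma^{1/2}_{\Lambda,\omega\setminus\{e\}}(\nabla_eh=0).
\end{equation}
By Lemma~\ref{lem:compare} with $\cL=\Z$ and $T=\nabla_e$, this is at least $(2\sum_ke^{-k^2/4})^{-1}>1/8$. This proves the domination. The bound on $\nabla_eh$ follows from $\Sigma_0\le I$ in Lemma~\ref{lem:RSD}.

The odds~\eqref{eq:odds} are non-decreasing in $\omega$ and non-increasing in $\Lambda$. By Holley's criterion~\cite[Section 2.1]{Gr}, $\omega$ is stochastically smaller under $\nu_{\Lambda'}$ than under $\nu_\Lambda$. By~\eqref{eq:sub}, the function $u(\omega)=\gamma^{1/2}_{\Lambda,\omega}[h_x^2]$ is non-increasing. Hence $\nu_{\Lambda'}[u]\ge\nu_\Lambda[u]=v_\Lambda(x)$.

Under $\nu_{\Lambda'}$, given $\omega$ and the heights outside $\Lambda$, the function $h$ has a Gaussian law on a coset of $\cL(\Lambda,\omega)$. By Lemma~\ref{lem:RSD}, the conditional variance of $h_x$ is at least $u(\omega)$. The conditional mean therefore has second moment at most $v_{\Lambda'}(x)-v_\Lambda(x)$. Jensen's inequality removes the conditioning on $\omega$.
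\end{proof}

\subsection{Domination of polymers}
The next lemma uses sprinkling, as in~\cite{LSS}.

\begin{lemma}\label{lem:dom}
Let $E$ be a finite set and $0<p<1/2$. With each element $\tau$ of a countable set, associate a subset $c(\tau)\subset E$ and a number $w(\tau)\ge0$. Let $\cT$ be a random finite set of such elements. Assume that $\P(\cT=\cA)\le w(\tau)\P(\cT=\cA\setminus\{\tau\})$ whenever $\tau\in\cA$, and that
\[
\sum_{\tau:\,e\in c(\tau)}w(\tau)\,p^{-|c(\tau)|}\le p\quad\text{for every }e\in E.
\]
Then $c(\cT)=\bigcup_{\tau\in\cT}c(\tau)$ is dominated by Bernoulli percolation of parameter $2p$.
\end{lemma}

\begin{proof}
Let $\zeta$ be an independent percolation of parameter $p$, and put $Y=c(\cT)\cup\zeta$. Fix $e$ and $y\subset E\setminus\{e\}$, and let $\cE=\{Y\setminus\{e\}=y\}$. The conditional probability of $\cE$ given $\cT=\cA$ is
\[
\psi(\cA)=\ind_{\{c(\cA)\setminus\{e\}\subset y\}}\,p^{|y\setminus c(\cA)|}(1-p)^{|E|-1-|y|}.
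\]
For $\tau\in\cA$ we have $\psi(\cA)\le p^{-|c(\tau)|}\psi(\cA\setminus\{\tau\})$. Summing over $\cA\ni\tau$ gives
\[
\P(\tau\in\cT,\ \cE)\le w(\tau)\,p^{-|c(\tau)|}\,\P(\cE).
\]
Also $\P(e\in\zeta,\ \cE)=p\,\P(\cE)$. Hence $\P(e\in Y\mid\cE)\le2p$, and the claim follows by revealing the elements of $E$ one at a time.
\end{proof}

\subsection{Forks}
In this subsection, $H=(V,E)$ is a finite planar graph with degrees at most three. We use the following theorem of Lipton and Tarjan~\cite{LT}. For every $\theta>0$ there is $k(\theta)$, independent of $H$, such that some set $W$ of at most $\theta|V|$ vertices leaves only components of $H\setminus W$ with at most $k(\theta)$ vertices.

\begin{defn}
Let $A\subset E$ and $R<R'$. A vertex $x$ is an \emph{$(R,R')$-fork for $A$} if:
\begin{itemize}
\item the edges of $A$ with both ends in $B_R(x)$ connect $B_R(x)$;
\item the graph induced by $A$ on $B_{R'}(x)\setminus B_R(x)$ has at least three components, each of which is joined to $B_R(x)$ by an edge of $A$ and contains a vertex at distance $R'$ from $x$.
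\end{itemize}
\end{defn}

If three components of $H\setminus B_R(x)$ contain vertices at distance at least $R'$ from $x$, then $x$ is an $(R,R')$-fork for $E$. To see this, follow geodesics from $x$ to these vertices.

The next lemma is a finite form of the Burton--Keane argument~\cite{BK}.

\begin{lemma}\label{lem:forks}
For all $R$ and $\eps>0$ there is $R'>R$ such that, for every $H$ and every $A\subset E$, there are at most $\eps|V|$ $(R,R')$-forks for $A$.
\end{lemma}

\begin{proof}
Take $W$ as above with $\theta=\eps/(12\cdot4^R)$, and put $R'=\max(k(\theta),R+1)$. At most $3\cdot2^R|W|$ vertices are within distance $R$ of $W$. Among the other forks, choose a maximal family whose balls of radius $R$ are disjoint. It contains at least a proportion $1/(3\cdot4^R)$ of them. It suffices to show that this family has at most $3|W|$ members.

Build a graph as follows. Keep the edges of $A$ which have an end outside $W$. Replace each end in $W$ of such an edge by a separate leaf, called a terminal. There are at most $3|W|$ terminals. Finally, contract each chosen ball to a vertex.

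Let $x$ be a chosen fork. Its component in $H\setminus W$ lies in $B_{R'-1}(x)$. So each of the three components in the definition of a fork provides a terminal connected to the contracted ball $B_R(x)$. This vertex separates the three terminals from each other. Indeed, the other chosen balls are $A$-connected and disjoint from $B_R(x)$, so a path avoiding it would lift to an $A$-path in $B_{R'}(x)\setminus B_R(x)$.

In each component of the new graph, take a minimal subtree containing its terminals. Every contracted ball has degree at least three in one of these trees. Their number is therefore at most the number of terminals.
\end{proof}

\section{Main proofs}\label{sec:proofs}
\subsection{Coupling with maps of bounded degree (Theorem~\ref{thm:coupling})}\label{sec:pfcoupling}
\paragraph{Idea of the proof.}
The chords of a polymer could already have been present in $M$. Up to a constant factor per chord, this is as likely as the map without them. On the other hand, the procedure draws a prescribed chord only with probability of order $K^{-2}$.

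\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
We use the procedure of Section~\ref{sec:procedure}. By (P1) and (P2), every face of $\hat M$ has length at most $D$. This proves (a).

Call \emph{input} a map $\m\in\cC_n$ together with an admissible marking and a possible choice of $\mathbf x_F$ for each large face. Up to a normalisation depending only on $z$, its probability is
\begin{equation}\label{eq:input}
\frac{z^n}{|\cC_n|}\cdot\frac1{3^na(\m)}\cdot\prod_{F\text{ large}}\pi_F(\mathbf x_F).
\end{equation}
The \emph{output} consists of the cut map, its marking and the set of polymers.

The output determines the input. The gates of the polymers identify the chords; in case (Q), they show how each contracted chord is to be reopened. Erase the chords and join the halves of each subdivided edge into a long edge, marked on the side of the erased chord. This recovers $\m$, its marking and the chosen ports. The numbering of the ports is also determined. Indeed, if steps $j<j'$ of the contour of $\mathsf t_m$ traverse the edge between $i$ and its parent, then $x_j$ and $x_{j'}$ are the ends of the chord of $g_i$, and the oriented arc from $x_j$ to $x_{j'}$ lies on the side of $P_i$.

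Fix an input and one of its large faces $F$, which produces a polymer $\tau$ of size $m$. Define a second input by cutting $F$ alone. This gives a map $\m_1\in\cC_{n_1}$ with $n_1\le n+3m$, marked as in Section~\ref{sec:procedure}. For the other large faces we keep the same choices of ports.

By (P1) and (P2), the large faces of $\m_1$ are exactly the large faces of $\m$ other than $F$, and they have the same circles and ports. So the new marking is admissible, and the factors of these faces in~\eqref{eq:input} are unchanged. The second input has the same output as the first, except that $\tau$ is removed from the set of polymers.

We have $\deg F\le\ell(F)\le4Km$. By (F2), Lemma~\ref{lem:LLL} and~\eqref{eq:entropy}, the ratio of the probabilities of the two inputs is
\[
\Big(\frac3z\Big)^{n_1-n}\,\frac{|\cC_{n_1}|}{|\cC_n|}\,\frac{a(\m_1)}{a(\m)}\,\pi_F(\mathbf x_F)
\le\Big(6^3\cdot C_0\cdot2\cdot\frac{400}{K^2}\Big)^m.
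\]
Since $D=10K$, we can fix $K$ so large that this is at most $(8D)^{-m}$. Summing over the markings of $\hat\m$ proves (b).
\end{proof}

\subsection{Planar graphs of degree at most three (Proposition~\ref{prop:cubic})}
\paragraph{Idea of the proof.}
As in the work of Lammers~\cite{La} and Lammers--Ott~\cite{LO}, reflections of the heights about $1/2$ and $-1/2$ give two edge-disjoint percolations, which cannot cross on a graph of degree three. If the variance at $x$ has stopped growing, both percolations connect a ball around $x$ to the boundary. They have the same law, so Zhang's argument works without lattice symmetry, as in Glazman--Harel--Zelesko~\cite{GHZ}. It produces a fork at $x$ with positive probability, and Lemma~\ref{lem:forks} shows that this can happen only for few $x$.

\medskip
Let $H=(V,E)$ be a finite planar graph with degrees at most three. Let $h$ have law $\nu_\Lambda$, and let $(U_e)_{e\in E}$ be independent uniform variables on $[0,1]$, independent of $h$. For integers $i,j\le0$, put
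\[
p(i,j)=1-\frac{\varphi(1-i-j)}{\varphi(j-i)},
\]
and put $p(i,j)=0$ if $i>0$ or $j>0$. The ratio $\varphi(k+1)/\varphi(k)$ is non-increasing in $k$, and $1-i-j\ge j-i$ when $j\le0$. Hence the symmetric function $p$ is non-increasing in each variable. Define
\[
A^-=\{e=uv:\ U_e<p(h_u,h_v)\},\qquad
A^+=\{e=uv:\ 1-U_e<p(-h_u,-h_v)\}.
\]

These two sets have the same law. They are disjoint, since an edge in both would have height $0$ at both ends, while $p(0,0)<1/2$. In particular, $\P(e\in A^-)\le1/2$. Moreover, $A^-$ is a non-increasing function of $(h,U)$, so it is positively associated by Lemma~\ref{lem:logconc}. Put $\eps_0=40^{-10}/4$.

\begin{lemma}\label{lem:zhang}
For all $R\ge1$ and $t>0$ there is $\delta=\delta(R,t)>0$ with the following property. Let $R<R'<R''$ and $B_{R''}(x)\subset\Lambda\subsetneq V$. Assume that $x$ is not an $(R',R'')$-fork for $E$, and that
\[
v_\Lambda(x)\le t,\qquad v_\Lambda(x)-v_{B_{R-1}(x)}(x)\le\eps_0.
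\]
Then $x$ is an $(R,R')$-fork for $A^-$ with probability at least $\delta$.
\end{lemma}

\begin{proof}
All balls are centred at $x$. An \emph{$A^\pm$-arm} is a self-avoiding path in $A^\pm$ which starts with an edge leaving $B_R$, does not return to $B_R$, and ends outside $\Lambda$.

\smallskip
\emph{Step 1: one arm.} Let $\cE_0$ be the event that there is no $A^-$-arm. Write $h_u-1/2=s_ub_u$, with $s_u=\pm1$ and $b_u>0$. The weight of an edge $uv$ is
\[
\varphi(b_u+b_v)+\big(\varphi(b_u-b_v)-\varphi(b_u+b_v)\big)\ind_{\{s_u=s_v\}}.
\]
Call $e=uv$ open if $s_u=s_v$ and $U_e<1-\varphi(b_u+b_v)/\varphi(b_u-b_v)$. This is the Edwards--Sokal coupling for the signs. Given $b$ and the open edges, the open clusters contained in $\Lambda$ carry independent fair signs. The other open clusters have sign $-1$, and they are exactly the $A^-$-clusters which meet $V\setminus\Lambda$.

So $\cE_0$ is determined by the open edges, and on $\cE_0$ the sign $s_x$ is fair. Hence $\E[h_x\ind_{\cE_0}]=\P(\cE_0)/2$. On the other hand, $\cE_0$ is determined by $U$ and the heights outside $B_{R-1}$. By Lemma~\ref{lem:annealed}(b) and the Cauchy--Schwarz inequality, $\P(\cE_0)/2\le\sqrt{\eps_0\P(\cE_0)}$. Thus
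\begin{equation}\label{eq:onearm}
\P(\cE_0)\le40^{-10}.
\end{equation}

\emph{Step 2: ten alternating arms.} Embed $H$ in the sphere, contract a spanning tree of $B_R$ to a point $o$, and delete the other edges inside $B_R$. List the edges leaving $B_R$ in their cyclic order around $o$. For an interval $I$ of this list, let $\beta(I)$ be the probability that no $A^-$-arm starts with an edge of $I$. By positive association, adding one edge to $I$ reduces $\beta(I)$ by a factor of at most $2$.

From the start of the list, repeatedly remove the shortest interval with $\beta(I)\le1/20$. Each removed interval has $\beta(I)>1/40$. If we could remove at most nine intervals, the remainder would have $\beta>1/20$. Positive association would then give $\P(\cE_0)>40^{-10}$, contradicting~\eqref{eq:onearm}.

We thus find consecutive intervals $I_1,\dots,I_{10}$ with $\beta(I_j)\le1/20$. Recall that $A^+$ has the same law as $A^-$. By a union bound, with probability at least $1/2$, an $A^-$-arm starts in every odd-numbered interval and an $A^+$-arm starts in every even-numbered interval.

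\smallskip
\emph{Step 3: separation.} Assume that these ten arms exist. At most two components of $H\setminus B_{R'}$ reach distance $R''$. So three of the five $A^+$-arms end in the same component $O$. Their first edges divide the cyclic order into three gaps, and we choose an $A^-$-arm starting in each gap. Let $u_1,u_2,u_3$ be the second vertices of these three arms.

Suppose that two of the $u_i$ are joined by an $A^-$-path in $B_{R'}\setminus B_R$. Together with the first edges of their arms, this gives a simple cycle through $o$. Two of the three $A^+$-arms start on different sides of this cycle. They cannot meet it outside $o$. Indeed, their last vertices lie outside $B_{R'}$, and an inner vertex on the cycle would be incident to two edges of $A^+$ and two edges of $A^-$. So these two arms end on different sides of the cycle. This is impossible, since $O$ is connected and disjoint from the cycle.

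Let $\cE_1$ be the event that the graph induced by $A^-$ on $B_{R'}\setminus B_R$ has three components, each containing a vertex at distance $R'$ and a vertex of non-positive height at distance $R+1$. We have shown that $\P(\cE_1)\ge1/2$.

\smallskip
\emph{Step 4: closing the fork.} By Lemma~\ref{lem:annealed}(a), each height at distance $R+1$ has $L^2$ norm at most $\sqrt t+\sqrt2(R+1)$. So there is $t'=t'(R,t)$ such that the event $\cE_2$ that all these heights lie in $[-t',t']$ has probability at least $3/4$. The event $\cE_1\cap\cE_2$ has probability at least $1/4$. It is determined by the heights outside $B_R$ and the variables $U_e$ of the edges not meeting $B_R$.

Condition on these variables. On $\cE_2$, there are only finitely many possibilities for the graph formed by the edges meeting $B_R$ and for its boundary heights. So, with conditional probability at least some $\delta'(R,t)>0$, we have $h=0$ on $B_R$ and $U_e<p(0,0)$ for all edges meeting $B_R$. In that case $A^-$ contains every edge inside $B_R$, and every edge from $B_R$ to a vertex of non-positive height. On $\cE_1$, this makes $x$ a fork. We may take $\delta=\delta'/4$.
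\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cubic}]
Put $t=800/\eps^2$ and $J=\lceil8t/(\eps\eps_0)\rceil$. We define radii $1=r_0<r_1<\dots<r_J=r$ which depend only on $\eps$. Given $r_j$, let $R_j=r_j+1$ and $\delta_j=\delta(R_j,t)$. Apply Lemma~\ref{lem:forks} to $R_j$ and $\eps\delta_j/8$ to obtain $R_j'$. Apply it again to $R_j'$ and $\eps/8$ to obtain $R_j''$. Finally, put
\[
\theta_j=\frac{\eps}{24\cdot2^{R_j''}},\qquad r_{j+1}=\max\big(k(\theta_j),R_j''\big).
\]

Let $|V|>3\cdot2^r$, so that all balls of radius $r$ are proper subsets of $V$. Write $v_j(x)=v_{B_{r_j}(x)}(x)$, which is non-decreasing in $j$, and let $Z=\{x:v_J(x)\le t\}$. By Lemma~\ref{lem:logconc}, we have $\nu_{B_r(x)}(h_x=0)\le\eps/2$ for $x\notin Z$. It remains to prove that $|Z|\le\eps|V|/2$.

There is $j<J$ with $\sum_{x\in Z}(v_{j+1}(x)-v_j(x))\le t|V|/J$. Fix such a $j$. Let $W$ be the set given by the Lipton--Tarjan theorem for $\theta_j$, and put $\Lambda=V\setminus W$. Since $|V|>k(\theta_j)$, the set $W$ is non-empty. Remove from $Z$:
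\begin{itemize}
\item the vertices with $v_{j+1}(x)-v_j(x)>\eps_0$;
\item the $(R_j',R_j'')$-forks for $E$;
\item the vertices within distance $R_j''$ of $W$.
\end{itemize}
Each of these three steps removes at most $\eps|V|/8$ vertices. Let $Z'$ be the set that remains.

Under $\nu_\Lambda$, the heights on different components of $\Lambda$ are independent. The component of $x\in Z'$ lies in $B_{r_{j+1}}(x)$, so $v_\Lambda(x)\le v_{j+1}(x)$. Lemma~\ref{lem:zhang} therefore applies to every $x\in Z'$. Hence the expected number of $(R_j,R_j')$-forks for $A^-$ is at least $\delta_j|Z'|$. By the choice of $R_j'$, it is at most $\eps\delta_j|V|/8$. So $|Z'|\le\eps|V|/8$ and $|Z|\le\eps|V|/2$.
\end{proof}

\subsection{Delocalisation (Theorem~\ref{thm:deloc})}
\paragraph{Idea of the proof.}
We replace the dual of $\hat M$ by a graph $H$ of degree at most three. Making whole polymers rigid would be too costly for Lemma~\ref{lem:dom}. However, the trees $\mathsf t_m$ are balanced, so every vertex lies within $s$ generations of a core which contains only a proportion $2^{-s}$ of the tree. We make only the cores rigid, and pay for the last $s$ generations by raising the temperature.

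\begin{proof}[Proof of Theorem~\ref{thm:deloc}]
Let $D$, $M$, $\hat M$ and $\cT$ be as in Theorem~\ref{thm:coupling}. Let $G$ be the dual of $M$. We identify the vertices and edges of $G$ with the faces and edges of $M$.

\smallskip
\emph{Step 1: the graph $H$.} In the dual of $\hat M$, replace each vertex $P$ of degree $d$ by a path with $d$ vertices, and attach the half-edges of $P$ to these vertices in their cyclic order. Let $\iota(P)$ be the first vertex of this path. We make all choices as functions of $\hat M$ only. The resulting graph $H$ is planar, has degrees at most three, and satisfies
\[
|V(H)|=2|E(\hat M)|\le5|E(M)|.
\]
If a gate leads from $P$ to $P'$, then these faces are adjacent or, in case (Q), have a common neighbour. We can therefore fix, for every gate, a path in $H$ of length at most $3D$ from $\iota(P)$ to $\iota(P')$.

For a face $F$ of $M$ with pieces $P_1,P_2,\dots$, put $\iota(F)=\iota(P_1)$. This defines an injection of $V(G)$ into $V(H)$. Every vertex of $H$ belongs to a piece of a face of $M$, and the ends of an edge of $H$ belong to equal or adjacent faces of $M$. Hence
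\begin{equation}\label{eq:dist}
d_H(\iota(F),\iota(F'))\ge d_G(F,F').
\end{equation}

For an edge $e$ of $M$, let $e'$ be $e$ itself if $e$ is not subdivided, and one of its halves otherwise. We regard $e'$ as an edge of $H$. The map $e\mapsto e'$ is injective, and $e'$ joins pieces of the faces on the two sides of $e$.

\smallskip
\emph{Step 2: the rigid edges.} Fix an integer $s$ so large that
\begin{equation}\label{eq:s}
20^{3D2^{-s}}\le2,\qquad2^{3D+2}\sum_{m\ge2^s}(m+1)4^{-m}\le\frac1{40}.
\end{equation}
Put $L=3Ds+D$, $b=3\cdot2^{L+2}$ and $\lambda_*=1/(2b^2)$. Fix $\eta\in(0,1)$ such that $b\,20^b\,\eta/(1-\eta)\le1/40$. These constants depend only on $D$.

For a polymer $\tau$ of size $m$, define its \emph{core} $c(\tau)\subset E(H)$ as the union of the paths of the gates $g_i$ with $2\le i\le(m+1)2^{-s}$. Then $|c(\tau)|\le3Dm2^{-s}$, and the core is empty if $m<2^s$.

Suppose that the core of $\tau$ contains a given edge $g$. Then some $\iota(P_i)$ is one of the at most $2^{3D+2}$ vertices within distance $3D$ of $g$. Given $m$, $i$ and $P_i$, there are at most $D^m$ possibilities for $\tau$, as one sees by exploring $\mathsf t_m$ from $i$. By~\eqref{eq:s},
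\begin{equation}\label{eq:sum}
\sum_{\tau:\,g\in c(\tau)}(8D)^{-|\tau|}\,20^{|c(\tau)|}
\le2^{3D+2}\sum_{m\ge2^s}(m+1)\,8^{-m}2^m\le\frac1{40}.
\end{equation}

For an edge $g$ of $H$, let $N(g)$ be the set of edges which have an endpoint within distance $L$ of an endpoint of $g$. Then $|N(g)|\le b$, and $g_1\in N(g_2)$ if and only if $g_2\in N(g_1)$. Conditionally on everything constructed so far, let $X$ be a Bernoulli percolation of parameter $\eta$ on $E(H)$. Put
\[
\omega^*=\bigcup_{\tau\in\cT}c(\tau)\ \cup\ \bigcup_{g\in X}N(g).
\]

We apply Lemma~\ref{lem:dom} with $p=1/20$ to the family $\cT\cup X$, conditionally on $\hat M$. A polymer $\tau$ has weight $(8D)^{-|\tau|}$. An edge $g$ has weight $\eta/(1-\eta)$ and associated set $N(g)$. The hypotheses follow from Theorem~\ref{thm:coupling}(b), from~\eqref{eq:sum} and from the choice of $\eta$. So, given $\hat M$, the set $\omega^*$ is dominated by percolation of parameter $1/10$. By Lemmas~\ref{lem:compare} and~\ref{lem:annealed}(a), for all $y\in\Lambda\subsetneq V(H)$,
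\begin{equation}\label{eq:anneal}
\E\big[\gamma^{1/2}_{\Lambda,\omega^*}(h_y=0)\,\big|\,\hat M\big]\le\nu_\Lambda(h_y=0).
\end{equation}

\emph{Step 3: comparison of $G$ with $H$.} Let $h$ be a function on $V(H)$ whose increments vanish on $\omega^*$. Let $P_i$ be a piece of a face $F$, and put $i_0=\max(1,\lfloor i2^{-s}\rfloor)$. Either $i_0=1$, or the core joins $\iota(P_{i_0})$ to $\iota(F)$. In both cases, $h$ takes the same value at these two vertices. Moreover, every vertex of the path replacing $P_i$ is within distance $L$ of $\iota(P_{i_0})$.

It follows that, for every edge $e$ of $G$, the increment $\nabla_e(h\circ\iota)$ is the increment of $h$ along a path contained in $N(e')$. This has two consequences. First, $\nabla_e(h\circ\iota)=0$ for every edge of $X_G=\{e:e'\in X\}$. Second, by the Cauchy--Schwarz inequality,
\[
\lambda_*\sum_{e\in E(G)}\big(\nabla_e(h\circ\iota)\big)^2
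\le\lambda_*b\sum_{e\in E(G)}\ \sum_{g\in N(e')}(\nabla_gh)^2
\le\frac12\sum_{g\in E(H)}(\nabla_gh)^2.
\]

Let $F\in V(G)$ and assume that $B_r(F)\ne V(G)$. By~\eqref{eq:dist}, we have $B_r(\iota(F))\ne V(H)$, and $h\mapsto h\circ\iota$ maps $\cL(B_r(\iota(F)),\omega^*)$ into $\cL(B_r(F),X_G)$. Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:GH}
\gamma^{\lambda_*}_{B_r(F),X_G}(h_F=0)\le\gamma^{1/2}_{B_r(\iota(F)),\omega^*}(h_{\iota(F)}=0).
\end{equation}

\emph{Step 4: passage to the limit.} For a graph $G'$ and a vertex $x$, let $q_r(G',x)$ be the mean of $\gamma^{\lambda_*}_{B_r(x),X'}(h_x=0)$, where $X'$ is a Bernoulli percolation of parameter $\eta$ on $G'$. If $B_r(x)$ contains all vertices, put $q_r(G',x)=0$. This quantity lies in $[0,1]$, depends only on the ball of radius $r+1$, and is non-increasing in $r$.

Since $e\mapsto e'$ is injective, $X_G$ is a Bernoulli percolation of parameter $\eta$ given $M$. Let $\eps>0$ and take $r$ from Proposition~\ref{prop:cubic}. Sum~\eqref{eq:GH} over $F$, and bound the right-hand side by the sum over all vertices $y$ of $H$ with $B_r(y)\ne V(H)$. By~\eqref{eq:anneal} and Proposition~\ref{prop:cubic},
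\begin{equation}\label{eq:finite}
\E\Big[\sum_{F\in V(G)}q_r(G,F)\Big]\le5\eps\,\E|E(M)|+3\cdot2^r.
\end{equation}
The last term accounts for the case $|V(H)|\le3\cdot2^r$.

Given that $M$ has $n$ edges, $G$ has the law of $G_n$. This law is invariant under re-rooting at a uniform half-edge. Put $u_n=\E[q_r(G_n,\rho)/\deg\rho]$. Then~\eqref{eq:finite} reads
\[
\sum_n2nu_nz^n\le\sum_n(5\eps n+3\cdot2^r)\,z^n,
\]
where the sums run over the allowed values of $n$. By (F1), $u_n$ converges to $\E[q_r(G_\infty,\rho)/\deg\rho]$. Letting $z\uparrow1$, we see that this limit is at most $5\eps/2$. Since $\eps$ is arbitrary and $q_r$ is non-increasing in $r$,
\begin{equation}\label{eq:qr}
\lim_{r\to\infty}q_r(G_\infty,\rho)=0\quad\text{almost surely}.
\end{equation}

\emph{Step 5: Gaussian mixtures.} Put $\eta_0=\eta(1-e^{-\lambda_*/2})$, and fix a realisation of $G_\infty$ for which~\eqref{eq:qr} holds. Let $f$ be a Gaussian mixture with $f(1)\ge1-\eta_0$. Its mixing measure satisfies $\kappa((\lambda_*,\infty))\le\eta$.

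Let $\Lambda\supset B_r(\rho)$ be finite, and let $\boldsymbol\lambda=(\lambda_e)$ be independent variables with law $\kappa$. Consider the model on $\Lambda$ with weight $\exp(-\frac12\sum_e\lambda_e(\nabla_eh)^2)$. Let $Z(\boldsymbol\lambda)$ be its partition function and $q(\boldsymbol\lambda)$ the probability that $h_\rho=0$. The function $Z$ is non-increasing, and $q$ is non-decreasing by Lemma~\ref{lem:compare}. By Harris' inequality,
\[
\mu^f_\Lambda(h_\rho=0)=\frac{\E[Z(\boldsymbol\lambda)q(\boldsymbol\lambda)]}{\E[Z(\boldsymbol\lambda)]}\le\E[q(\boldsymbol\lambda)].
\]
Lemma~\ref{lem:compare} also gives $q(\boldsymbol\lambda)\le\gamma^{\lambda_*}_{B_r(\rho),X'}(h_\rho=0)$ with $X'=\{e:\lambda_e>\lambda_*\}$. The set $X'$ is a Bernoulli percolation of parameter at most $\eta$. Hence $\mu^f_\Lambda(h_\rho=0)\le q_r(G_\infty,\rho)$. The theorem follows from~\eqref{eq:qr} and the observation after~\eqref{eq:posdef}.
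\end{proof}

\subsection{Localisation (Proposition~\ref{prop:loc} and Corollary~\ref{cor:crit})}
\begin{proof}[Proof of Proposition~\ref{prop:loc}]
Put $S=\sum_{k\ne0}f(k)<1/3$ and write $f=(1-S)\ind_{\{0\}}+g$. Then $g\ge0$ and $g(0)=S=\sum_{k\ne0}g(k)$, so $g$ is positive definite. Expand the product defining $\mu^f_\Lambda$, and let $\omega$ be the set of edges at which the first term is chosen. This gives a joint law of $(h,\omega)$ under which the edges of $\omega$ are rigid.

Fix an edge $e$ meeting $\Lambda$, and fix $\omega\setminus\{e\}$. Let $Z(k)$ be the sum, over all $h$ with $\nabla_eh=k$, of the product of the factors of the other edges. The weight of $e\in\omega$ is $(1-S)Z(0)$. By Lemma~\ref{lem:posdef}, the weight of $e\notin\omega$ is $\sum_kg(k)Z(k)\le2SZ(0)$. So $\omega$ dominates percolation of parameter $(1-S)/(1+S)>1/2$ on the edges meeting $\Lambda$.

If $\omega$ connects $x$ to the complement of $\Lambda$, then $h_x=0$. Hence $\mu^f_\Lambda(h_x=0)$ is at least the probability that $x$ lies in an infinite cluster of a percolation of this parameter on $G_\infty$. This probability is positive by (F3).
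\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
By Lemma~\ref{lem:compare}, $\gamma^\lambda_{\Lambda,\emptyset}(h_x=0)$ decreases to a limit as $\Lambda\uparrow V$, and this limit is non-decreasing in $\lambda$. By~\eqref{eq:posdef}, it vanishes either for all $x$ or for none. Let $\lambda_c$ be the supremum of the values of $\lambda$ for which it vanishes. Theorem~\ref{thm:deloc} gives $\lambda_c\ge2\eta_0$, since $e^{-\eta_0}\ge1-\eta_0$. Proposition~\ref{prop:loc} gives $\lambda_c\le4$, since $\sum_{k\ne0}e^{-2k^2}<1/3$. The variance bound for $\lambda>\lambda_c$ follows from Lemma~\ref{lem:logconc}.
\end{proof}

\end{document}
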